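\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Freq}{\operatorname{Freq}}
\newcommand{\oW}{\overline{W}}
\newcommand{\oZ}{\overline{Z}}

\title[Translation surfaces of large complexity]{Translation surfaces of large complexity:\\ Escape of mass and invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $\SL(2,\R)$-orbit of a translation surface of unit area, with no assumption on its topology, singularities or symmetries. We find that if the surface is not of finite type, then its largest embedded disk becomes arbitrarily small at most times in most directions. Consequently every probability measure on finite area translation surfaces which is invariant under $\SL(2,\R)$, or just under the upper triangular subgroup, is carried by surfaces of finite type. These results come from one inequality, which also applies to closed surfaces: for every invariant measure in genus $g$, an embedded disk of radius greater than $r$ occurs with probability at most $Cr^{-8}/g$, where $C$ is an absolute constant. The dependence on $g$ is optimal. The proof uses value distribution theory on the complex surface swept out by a Teichm\"uller disk.
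\end{abstract}

\maketitle

\section*{Introduction}

Veech \cite{V} showed that the surface $\bX_n$ glued from two regular $n$-gons has a lattice of affine symmetries. Hooper \cite{H1} found that suitable affine images of these surfaces converge to a surface $\bP_1$ of infinite genus which retains this property, and in \cite{H2} he compared the hyperbolic affine automorphisms $\phi$ of $\bP_1$ with pseudo-Anosov maps. The comparison breaks down at recurrence. The surface has infinite area, and for two cylinders $\mathcal A$ and $\mathcal B$ the area of $\phi^n(\mathcal A)\cap\mathcal B$ decays like $n^{-3/2}$. There are also surfaces of infinite genus and finite area, such as those of Chamanara \cite{Ch}, and these look like better candidates for a theory parallel to that of closed surfaces. The book \cite{DHV} contains many examples.

The theory of closed surfaces is driven by recurrence of the $\SL(2,\R)$ action. Every orbit in a stratum spends most of its time in a compact set \cite{EMa} and equidistributes with respect to an invariant probability measure \cite{EMM}, and these measures have been classified \cite{EMi}. Parts of such a theory exist for infinite surfaces. Hooper topologized the space of all pointed translation surfaces \cite{H3}, and criteria deducing ergodicity of a straight-line flow from recurrence of a Teichm\"uller geodesic were proved in \cite{T} and \cite{HT}. What has been missing is a source of recurrence, namely an invariant probability measure on surfaces of infinite type. We show that in finite area there is no such measure, and that in fact each individual orbit escapes to infinity on average.

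For us a translation surface is connected and has no singular points, so cone points and marked points are treated as punctures. We say $S$ is of \emph{finite type} if it is obtained from a closed translation surface of genus $g$ by removing a finite number $k$ of points, including all cone points. The \emph{complexity} of such a surface is $d(S)=3g-3+k$, except that a closed torus has complexity one. For every other surface of finite area, in particular for one of infinite genus, we set $d(S)=\infty$.

Let $\rho(S)$ be the supremum of the radii of Euclidean disks embedded in $S$. In the space of \cite{H3}, the surfaces with an embedded disk of a given radius about the basepoint form a compact set, and the interiors of these sets cover the space. So $\rho$ tends to zero along a sequence exactly when the sequence leaves every compact set for all choices of basepoints. Let $g_t$ be the diagonal matrix with entries $e^t$ and $e^{-t}$, and let $R_\theta$ be rotation by $\theta$. We measure how often the orbit of $S$ contains a large disk by
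$$
\Freq_T(S,r)=\frac{1}{2\pi T}\,\mathrm{Leb}\,\big\{(t,\theta)\in[0,T]\times[0,2\pi]:~\rho(g_tR_\theta S)>r\big\}.
$$

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ so that for every translation surface $S$ of unit area and every $r>0$,
$$
\limsup_{T\to\infty}\ \Freq_T(S,r)\ \le\ \frac{C}{r^8\,d(S)}.
$$
When $d(S)=\infty$ the right side is zero.
\end{theorem}

Since $\rho\le\pi^{-1/2}$ in unit area, the case of infinite complexity can be restated as follows.

\begin{corollary}
\label{cor:escape}
If $S$ has unit area and is not of finite type, then
$$
\lim_{T\to\infty}\frac1T\int_0^T\int_0^{2\pi}\rho(g_tR_\theta S)\,d\theta\,dt=0.
$$
\end{corollary}

For a surface in a stratum the same averages stay bounded away from zero \cite{EMa}. Thus finite type is characterized dynamically among all surfaces of finite area.

To discuss invariant measures we do not need to choose a moduli space. Let $P\subset\SL(2,\R)$ be the group of upper triangular matrices with positive diagonal. An \emph{invariant family} consists of a probability space $(\Xi,\nu)$ with a measurable, measure-preserving action of $P$, and a unit area translation surface $S_x$ for each $x\in\Xi$, so that $S_{hx}$ is isomorphic to $hS_x$ for all $h\in P$. We require only that $\rho(S_x)$ and $d(S_x)$ be measurable functions of $x$.

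\begin{theorem}
\label{thm:measures}
In every invariant family, almost every surface is of finite type.
\end{theorem}

So allowing arbitrary surfaces of finite area adds no invariant measures to those on strata (with marked points), which are the subject of the classification of Eskin and Mirzakhani \cite{EMi}. Both the diagonal and the unipotent subgroups of $P$ are needed here. The Veech group of Chamanara's surface contains hyperbolic and parabolic elements, so each of these subgroups has a periodic orbit made of surfaces of infinite genus.

Because its constant is absolute, Theorem \ref{thm:main} also says something about closed surfaces of large genus.

\begin{theorem}
\label{thm:genus}
There are absolute constants $C,c>0$ so that the following hold for all $g\ge2$.
\begin{enumerate}
\item Every $P$-invariant probability measure $\nu$ on a stratum of unit area surfaces of genus $g$ satisfies
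$$
\nu\{\rho>r\}\le\frac{C}{r^8g}\quad\text{for all $r>0$},\qquad\text{and}\qquad\int\rho\,d\nu\le Cg^{-1/8}.
$$
\item The invariant probability measure on the orbit of $\bX_{2g+1}$, scaled to unit area, satisfies $\nu\{\rho>\frac15\}\ge c/g$.
\end{enumerate}
\end{theorem}

The closest earlier result we know is due to Masur, Rafi and Randecker \cite{MRR}. For the Masur--Veech measure on a stratum of large genus, they bound the expected radius of the largest immersed disk by $20\sqrt{\log g/g}$. For that measure this is much stronger than our bound. Their proof relies on asymptotics of volumes of strata, and they point out that it does not reach the hyperelliptic components. Theorem \ref{thm:genus} concerns only embedded disks, but it covers all orbit closures at once.

The simplest invariant family is the orbit of a finite area surface whose Veech group is a lattice. The question of whether such a surface can have infinite type appears in \cite[\S2]{HT} and \cite{ARSVW}. This special case of Theorem \ref{thm:measures}, combined with a standard argument, shows that the infinite area and the decay observed on $\bP_1$ are not accidents of that example.

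\begin{corollary}
\label{cor:lattice}
Suppose the Veech group of $S$ contains a lattice in $\SL(2,\R)$ and $S$ is not of finite type. Then $S$ has infinite area. Moreover $\Area(\phi^n(\mathcal A)\cap\mathcal B)\to0$ for every area-preserving hyperbolic affine automorphism $\phi$ and all sets $\mathcal A$ and $\mathcal B$ of finite area.
\end{corollary}

We do not know whether the time averages in Corollary \ref{cor:escape} tend to zero in almost every individual direction. We also make no claim that the exponent $8$ is optimal.

Here is the idea of the proof. The surfaces in the Teichm\"uller disk of $S$ fit together into a complex surface $X=\D\times S$, in which the \emph{fibers} $\{z\}\times S$ and the \emph{leaves} $\D\times\{p\}$ are holomorphic curves. If $d(S)\ge n$, then $X$ carries $n$ independent holomorphic functions whose rate of growth depends on neither $S$ nor $n$. When $n$ is large we can combine them into a holomorphic map $F$ which vanishes to high order inside each member of a net of large disks. Jensen's formula bounds the average amount by which $\log|F|$ varies along leaves, and this is where finite area is used. On the other hand, the leaves do not form a holomorphic foliation, and we show that because of this a map with a zero of high order must vary rapidly along nearby leaves. So large disks are rare.

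Playing the number of holomorphic functions against their order of vanishing is an old method on pseudoconcave manifolds \cite{A}, and our use of it was suggested by the weak Lefschetz theorems of \cite{NR}. The functions come from Bers' fiber space \cite{B2}, and we prescribe zeros using Blaschke--Potapov factors. The identity \eqref{eq:commutator} behind the local estimate is related to Forni's variational formula for the Cauchy--Riemann operators along a Teichm\"uller geodesic \cite{F}, which Trevi\~no applied to infinite surfaces in \cite{T}.

\subsection*{Organization of article}
\begin{itemize}
\item In \S\ref{sect:background} we set up notation, define the complex surface $X$, and state the classical results we use.
\item In \S\ref{sect:local} we prove the local estimate. This section takes place in a fixed region of $\C^2$.
\item In \S\ref{sect:global} we work on all of $X$.
\begin{itemize}
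\item In \S\ref{sect:boxes} we show that a large disk gives a copy of the region from \S\ref{sect:local}.
\item In \S\ref{sect:functions} and \S\ref{sect:zeros} we construct holomorphic maps with prescribed zeros.
\item In \S\ref{sect:jensen} we bound their variation along leaves.
\item In \S\ref{sect:frequency} we prove Theorem \ref{thm:main}.
\item In \S\ref{sect:measures} we prove Theorems \ref{thm:measures} and \ref{thm:genus}, and in \S\ref{sect:affine} we prove Corollary \ref{cor:lattice}.
\end{itemize}
\end{itemize}

\section{Background and notation}
\label{sect:background}

A translation surface $S$ is a connected surface with an atlas of charts to $\C$ whose transition functions are translations. We write $p$ both for a point and for its coordinate in such a chart, and we write $\omega$ for the holomorphic $1$-form $dp$. A matrix in $\SL(2,\R)$ acts by postcomposition with the charts, and this action preserves the complexity. The Veech group of $S$ is the group of derivatives of its affine automorphisms.

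Unless another measure is shown, integrals are taken with respect to Euclidean area in each complex variable. The letters $C$ and $c$ denote positive absolute constants which may change from line to line. A subscript indicates dependence on other data.

Let $Q(S)$ be the space of integrable holomorphic quadratic differentials on $S$. These are the differentials $h\omega^2$ with $h$ holomorphic and $\int_S|h|<\infty$. It is classical that $Q(S)$ is finite dimensional exactly when $S$ is conformally a closed Riemann surface of genus $g$ with $k<\infty$ punctures. The dimension is $3g-3+k$ when $2g-2+k>0$, and is one for a closed torus; see \cite{K,GL}. If $S$ has finite area, then $\omega$ is square integrable, so it extends holomorphically across any puncture. Therefore
$$
d(S)=\dim Q(S)\quad\text{for every translation surface of finite area.}
$$

If $d(S)\ge2$, then $S$ is conformally the quotient of the upper half plane $U$ by a Fuchsian group $\Lambda$. For $b\in\C\smallsetminus\{0,1\}$ put
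$$
\Phi_b(\zeta)=\frac1{\zeta(\zeta-1)(\zeta-b)}.
$$
The following combines Bers' approximation theorem \cite{B1} with the surjectivity of the Poincar\'e series operator $Q(U)\to Q(S)$. Both can be found in \cite{K,GL}.

\begin{theorem}[Bers]
\label{thm:bers}
The differentials $\sum_{\lambda\in\Lambda}\lambda^\ast(\Phi_b\,d\zeta^2)$ with $b\in\R\smallsetminus\{0,1\}$ span a dense subspace of $Q(S)$.
\end{theorem}

We give the unit disk $\D$ the hyperbolic metric $|dz|/(1-|z|^2)$, so that the distance from $0$ to $z$ is $\operatorname{artanh}|z|$. For $z\in\D$ define $A_z\in\SL(2,\R)$ by
$$
A_z(p)=\frac{p+z\bar p}{\sqrt{1-|z|^2}}.
$$
If $z=e^{-2i\theta}\tanh t$, then $A_z=R_{-\theta}g_tR_\theta$, and so $\rho(A_zS)=\rho(g_tR_\theta S)$.

We make $X=\D\times S$ into a complex surface using the local coordinates
$$
(z,\xi),\quad\text{where }\xi=p+z\bar p.
$$
Translating $p$ by $a$ adds $a+z\bar a$ to $\xi$, so the transition functions are holomorphic. The fiber over $z$ is conformally $A_zS$, and each leaf is a holomorphic disk. On the fiber over $z$, area in the coordinate $\xi$ is $1-|z|^2$ times area in the coordinate $p$.

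Let $Z$ be differentiation in $z$ with $p$ held fixed, and let $W$ be differentiation in $\xi$ with $z$ held fixed. These are globally defined vector fields of type $(1,0)$, tangent to the leaves and the fibers respectively. We have
$$
Z=\partial_z+\bar p\,\partial_\xi\quad\text{in the coordinates $(z,\xi)$},\qquad\text{and}\qquad W=\frac{\partial_p-\bar z\,\partial_{\bar p}}{1-|z|^2}\quad\text{on each fiber}.
$$
The field $W$ is holomorphic. The field $Z$ is not, because $\oW\bar p=(1-|z|^2)^{-1}$.

Let $u$ be a smooth plurisubharmonic function on $X$. We measure its variation along leaves by the \emph{energy density}
\begin{equation}
\label{eq:density}
e_u(z,p,q)=Z\oZ u(z,p)+\frac{|Zu(z,p)-Zu(z,q)|^2}{\big(1+|u(z,p)-u(z,q)|\big)^{4/3}},
\end{equation}
defined for $z\in\D$ and $p,q\in S$. Both terms are non-negative, since $u$ is subharmonic on each leaf.

\section{A local estimate}
\label{sect:local}

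In this section the translation surface is the plane. Let
$$
\Delta=\{|z|\le\tfrac12\},\qquad D_s=\{|p|\le s\},\qquad\Omega_s=\Delta\times D_s.
$$
For a smooth plurisubharmonic function $u$ defined near $\Omega_1$, its \emph{energy} is
$$
E(u)=\int_{\Delta\times D_1\times D_1}e_u.
$$
We say a holomorphic map \emph{vanishes to order $N$} at a point if all its derivatives of order less than $N$ vanish there. The result we need is the following.

\begin{lemma}
\label{lem:local}
There is an absolute constant $\kappa>0$ with the following property. Let $F$ be a holomorphic map from a connected neighborhood of $\Omega_1$ to $\C^n$ which is not identically zero and which vanishes to order $N\ge1$ at the origin. Then
$$
E\Big(\frac\kappa N\log\big(|F|^2+\epsilon\big)\Big)\ge1\quad\text{for all sufficiently small $\epsilon>0$.}
$$
\end{lemma}

A zero of high order forces $\log|F|$ to have a large Laplacian. We will therefore deduce the lemma from a bound on the full Laplacian in terms of the energy, which involves only derivatives along leaves.

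\begin{proposition}
\label{prop:mass}
If $u$ is smooth and plurisubharmonic near $\Omega_1$, then
$$
\int_{\Omega_{1/2}}\big(u_{z\bar z}+u_{\xi\bar\xi}\big)\le C\big(1+E(u)\big)^{3/2},
$$
where the partial derivatives are taken in the coordinates $(z,\xi)$.
\end{proposition}

Fix such a function $u$. The entries of its Levi form in the frame $Z,W$ are
$$
\alpha=Z\oZ u,\qquad\beta=W\oW u,\qquad\gamma=u_{z\bar\xi}+\bar p\,u_{\xi\bar\xi}.
$$
By plurisubharmonicity, $\alpha,\beta\ge0$ and $|\gamma|^2\le\alpha\beta$. Applying $\oW$ to $Zu=u_z+\bar p\,u_\xi$ gives $\oW Zu=\gamma+(1-|z|^2)^{-1}Wu$. Let $w$ be the function obtained from $u$ by subtracting, for each $z$, the mean of $u(z,\cdot)$ over $D_{1/2}$. Since $u-w$ depends only on $z$, we have $Ww=Wu$ and
\begin{equation}
\label{eq:commutator}
Ww=(1-|z|^2)\big(\oW Zw-\gamma\big).
\end{equation}
This identity expresses a derivative along fibers in terms of a derivative along leaves. We write $\|\cdot\|_s$ for the $L^1$ norm on $\Omega_s$.

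\begin{proposition}
\label{prop:fiber}
For $\frac12\le s<t\le1$ we have
$$
\|\beta\|_s+\|Ww\|_s\le\frac{C}{(t-s)^2}\big(\|Zw\|_t+\|\alpha\|_t\big).
$$
\end{proposition}

\begin{proof}
We prove the inequality on each fiber, and then it suffices to integrate over $\Delta$. On a fiber, $\oW$ is an operator with constant and uniformly bounded coefficients. Put $\delta=(t-s)/2$ and $\ell=s+\delta$.

Choose a smooth function $\chi$ with $0\le\chi\le1$ which equals one on $D_\ell$, is supported in $D_t$, and satisfies $|\nabla\chi|\le C\delta^{-1}$ and $|\nabla^2\chi|\le C\delta^{-2}$. Integrating by parts, using \eqref{eq:commutator}, and integrating by parts again gives
$$
\int\chi^2\beta=-\int\oW(\chi^2)\,Ww=(1-|z|^2)\int\Big(\oW^2(\chi^2)\,Zw+2\chi\,(\oW\chi)\,\gamma\Big).
$$
Since $|\gamma|\le\sqrt{\alpha\beta}$, we have $|2\chi(\oW\chi)\gamma|\le\frac12\chi^2\beta+C\delta^{-2}\alpha$. Absorbing the first of these terms on the left yields
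\begin{equation}
\label{eq:beta}
\int_{D_\ell}\beta\le C\delta^{-2}\int_{D_t}\big(|Zw|+\alpha\big).
\end{equation}

To estimate $Ww$ we use convolution in the coordinate $\xi$. Let $\varphi\ge0$ be a smooth radial function of $\xi$ with integral one which is supported in $\{|\xi|<\delta/2\}$ and satisfies $\int|\nabla\varphi|\le C\delta^{-1}$. Its support lies in $\{|p|<\delta\}$ because $|z|\le\frac12$. Set
$$
k=\frac1{\pi\xi}-\varphi\ast\frac1{\pi\xi}.
$$
As $\varphi$ is radial, $k$ vanishes for $|\xi|\ge\delta/2$ and $|k|\le1/(\pi|\xi|)$. So $\int|k|\le C$. Also $\oW k$ is the Dirac mass at zero minus $\varphi$. Since $\oW Ww=\beta$, on $D_s$ we have
$$
Ww=k\ast\beta+\varphi\ast Ww=k\ast\beta+(1-|z|^2)\big((\oW\varphi)\ast Zw-\varphi\ast\gamma\big).
$$
Using $|\gamma|\le\alpha+\beta$, we conclude that
$$
\int_{D_s}|Ww|\le C\delta^{-1}\int_{D_\ell}|Zw|+C\int_{D_\ell}(\alpha+\beta).
$$
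Together with \eqref{eq:beta} this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mass}]
Write $E=E(u)$ and observe that $\|\alpha\|_1\le E$. For $\frac12\le s\le1$ define
$$
Y(s)=1+\|Zw\|_s+\|Ww\|_s.
$$
Since $w$ is real and $|z|\le\frac12$, its full gradient in the variables $(z,p)$ is at most $C(|Zw|+|Ww|)$. The function $w$ has mean zero on $\Omega_{1/2}$, so the Sobolev--Poincar\'e inequality in real dimension four gives
$$
\|w\|_{L^{4/3}(\Omega_t)}\le C\,Y(t)\quad\text{uniformly for $\tfrac12\le t\le1$.}
$$
Now $Zw(z,p)$ is the mean over $q\in D_{1/2}$ of $Zu(z,p)-Zu(z,q)$, and $u(z,p)-u(z,q)=w(z,p)-w(z,q)$. By the Cauchy--Schwarz inequality and \eqref{eq:density},
$$
\|Zw\|_t\le CE^{1/2}\Big(\int_{\Delta\times D_t\times D_{1/2}}\big(1+|w(z,p)-w(z,q)|\big)^{4/3}\Big)^{1/2}\le CE^{1/2}\,Y(t)^{2/3}.
$$
We insert this into Proposition \ref{prop:fiber} and apply Young's inequality with exponents $\frac32$ and $3$. For $\frac12\le s<t\le1$ we obtain
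$$
Y(s)\le1+\frac{C}{(t-s)^2}\big(E^{1/2}Y(t)^{2/3}+E\big)\le2^{-7}Y(t)+\frac{C}{(t-s)^6}(1+E)^{3/2}.
$$
Iterating along the radii $s_j=1-2^{-j-2}$ shows that for every $J$,
$$
Y(\tfrac34)\le2^{-7J}Y(1)+C(1+E)^{3/2}\sum_{j<J}2^{-7j}2^{6j}.
$$
Because $u$ is smooth, $Y(1)$ is finite, and so $Y(\frac34)\le C(1+E)^{3/2}$. One more application of Proposition \ref{prop:fiber} gives $\|\beta\|_{1/2}\le C(1+E)^{3/2}$.

Finally, $u_{\xi\bar\xi}=\beta$, and since $\partial_z=Z-\bar pW$ we have $u_{z\bar z}\le2\alpha+2|p|^2\beta$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
For $\epsilon\ge0$ let $u_\epsilon=\frac\kappa N\log(|F|^2+\epsilon)$, with $\kappa$ still to be chosen. The ball $|z|^2+|\xi|^2\le\frac1{16}$ lies in $\Omega_{1/2}$. For $0<s\le\frac14$ let $M_\epsilon(s)$ be the mean of $u_\epsilon$ over the sphere $|z|^2+|\xi|^2=s^2$.

Since $u_0$ is plurisubharmonic and not identically $-\infty$, the function $M_0$ is finite and is convex in $\log s$. By the hypothesis on $F$ we have $M_0(s)\le2\kappa\log s+O(1)$ as $s\to0$. So all slopes of this convex function are at least $2\kappa$, and $M_0(\frac14)-M_0(\frac18)\ge2\kappa\log2$. By monotone convergence $M_\epsilon(s)\to M_0(s)$. Thus for small $\epsilon>0$, Green's formula and Proposition \ref{prop:mass} give
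$$
\kappa\le M_\epsilon(\tfrac14)-M_\epsilon(\tfrac18)\le C\big(1+E(u_\epsilon)\big)^{3/2}.
$$
The constant $C$ does not depend on $\kappa$, and we take $\kappa=2^{3/2}C$.
\end{proof}

\section{The total space of a Teichm\"uller disk}
\label{sect:global}

Until \S\ref{sect:measures}, we fix a translation surface $S$ of unit area and let $X=\D\times S$.

\subsection{Boxes}
\label{sect:boxes}

For $a\in\D$ let $m_a(z)=(z+a)/(1+\bar az)$. The image $m_a(\Delta)$ is a hyperbolic ball about $a$ of radius $\operatorname{artanh}\frac12<1$.

\begin{proposition}
\label{prop:box}
If $\rho(A_aS)>r$, then there is a holomorphic embedding of a neighborhood of $\Omega_1$ into $X$ of the form
$$
j(z,p)=\big(m_a(z),\iota(p)\big).
$$
For every smooth plurisubharmonic function $u$ on $X$ it satisfies
$$
\int_{m_a(\Delta)\times S\times S}e_u\ \ge\ r^4E(u\circ j).
$$
\end{proposition}

\begin{proof}
There is an embedded disk in $A_aS$ of radius greater than $r$. In a flat chart of $S$ which covers this disk and sends its center to zero, define $\iota(p)=rA_a^{-1}(p)$. Writing $p'=\iota(p)$, the definition of $A_a$ gives
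$$
r(p+z\bar p)=A_a(p')+z\,\overline{A_a(p')}=\frac{1+\bar az}{\sqrt{1-|a|^2}}\,\big(p'+m_a(z)\,\overline{p'}\,\big).
$$
So the $\xi$-coordinate of $j(z,p)$ is a non-vanishing holomorphic function of $z$ times $\xi$, and $j$ is holomorphic.

The map $j$ sends leaves to leaves, and so
$$
e_{u\circ j}(z,p,q)=|m_a'(z)|^2\,e_u\big(m_a(z),\iota(p),\iota(q)\big).
$$
Since $\iota$ is injective and multiplies area by $r^2$, the integral of $e_u$ over $m_a(\Delta)\times\iota(D_1)\times\iota(D_1)$ is $r^4E(u\circ j)$.
\end{proof}

\subsection{Holomorphic functions}
\label{sect:functions}

The next proposition is the only place where the complexity enters. It is important that the exponent in statement (2) is independent of $S$ and $n$.

\begin{proposition}
\label{prop:functions}
Let $n$ be an integer with $2\le n\le d(S)$. There is a holomorphic map $f=(f_1,\dots,f_n):X\to\C^n$ with $f_1=1$ so that:
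\begin{enumerate}
\item The functions $f_1(0,\cdot),\dots,f_n(0,\cdot)$ are linearly independent.
\item We have $\int_S|f(z,\cdot)|\le C_f(1-|z|)^{-2}$ for all $z\in\D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $S=U/\Lambda$ and lift the translation structure to $U$. Then $\D\times U$ is the universal cover of $X$, and $\Lambda$ acts on it holomorphically through the second factor.

Let $h_z:\C\to\C$ be the quasiconformal homeomorphism fixing $0$ and $1$ whose Beltrami differential is $z\,\bar\omega/\omega$ on $U$ and zero elsewhere. Then $h_0$ is the identity. By the theorem of Ahlfors and Bers \cite{AB}, $h_z(\zeta)$ is jointly continuous and is holomorphic in $z$.

Define $H(z,\zeta)=h_z(\zeta)$ on $\D\times U$. This function is holomorphic on each leaf. It is also holomorphic on each fiber, because $\xi$ has Beltrami differential $z\,\bar\omega/\omega$. So $\oZ H=\oW H=0$ in the sense of distributions, and $H$ is holomorphic.

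Fix $b\in\R\smallsetminus\{0,1\}$ and put $b(z)=h_z(b)$. Since $H(z,\cdot)$ omits the values $0$, $1$ and $b(z)$, the function
$$
G_b=(WH)^2\,\Phi_{b(z)}(H)
$$
is holomorphic on $\D\times U$. The Jacobian of $h_z$ with respect to flat area on $U$ is $(1-|z|^2)|WH|^2$. Changing variables and estimating the resulting integral near its poles gives
$$
(1-|z|^2)\int_U|G_b(z,\cdot)|\le\int_\C|\Phi_{b(z)}|\le C\Big(1+\log^+\frac1{|b(z)|}+\log^+\frac1{|1-b(z)|}\Big).
$$
The holomorphic functions $1/b(z)$ and $1/(1-b(z))$ omit $0$ and $1$. By Schottky's theorem, the right side is at most $C_b/(1-|z|)$.

It follows that the series $f^b=\sum_{\lambda\in\Lambda}G_b\circ\lambda$ converges locally in $L^1$, and hence locally uniformly. Its sum is a holomorphic function on $X$ with
$$
\int_S|f^b(z,\cdot)|\le C_b(1-|z|)^{-2}.
$$
On the fiber over zero we have $G_b\,\omega^2=\Phi_b\,d\zeta^2$. So by Theorem \ref{thm:bers}, the functions $f^b(0,\cdot)$ span a space of dimension at least $n$. We may therefore choose $n-1$ of them which are linearly independent together with the constant function $1$.
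\end{proof}

From now on we fix $n$ and $f$ as in the proposition. The constants $C_f$ depend only on $S$ and $f$.

\subsection{Prescribing zeros}
\label{sect:zeros}

We now impose many zeros on $f$. We do this without making it larger anywhere, and at a cost on the central fiber which is divided by $n$.

\begin{proposition}
\label{prop:zeros}
Let $N\ge1$, and let $x_i=(a_i,p_i)$ be finitely many points of $X$ with $a_i\ne0$. Put $L=\sum_i\log(1/|a_i|)$. There is a holomorphic map $F:X\to\C^n$ so that:
\begin{enumerate}
\item $F$ vanishes to order $N$ at every $x_i$.
\item We have $|F|\le|f|$ everywhere.
\item We have $\displaystyle\int_S\log|F(0,\cdot)|\ge-\frac{2N^2L}{n}-C_f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (1) asks that $\partial_z^j\partial_\xi^lF(x_i)=0$ for all $i$ and all $j+l<N$. There are at most $N^2$ of these vector conditions at each point. Starting with $F=f$, we impose them one at a time, in order of increasing $j$.

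Suppose the next derivative to be treated is $v=\partial_z^j\partial_\xi^lF(x_i)$. If $v\ne0$, let $\Pi$ be the orthogonal projection of $\C^n$ onto $\C v$, and replace $F$ by
$$
\Big(I-\Pi+\frac{z-a_i}{1-\bar a_iz}\,\Pi\Big)F.
$$
The matrix factor depends only on $z$. So by the Leibniz rule all earlier conditions still hold, and the derivative under consideration becomes $(I-\Pi)v=0$. The factor has operator norm at most one, and at $z=0$ its determinant has absolute value $|a_i|$.

At the end of this process we have $F=B(z)f$ with $\|B(z)\|\le1$, which gives (1) and (2). Moreover $\delta=|\det B(0)|$ satisfies $\log\delta\ge-N^2L$.

The singular values of $B(0)$ lie in $(0,1]$ and have product $\delta$. So the smallest is at least $\delta$ and the largest is at least $\delta^{1/n}$. Since $|f|\ge|f_1|=1$, there is a unit vector $y\in\C^n$ so that for all $p\in S$,
\begin{equation}
\label{eq:two bounds}
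|F(0,p)|\ge\delta\qquad\text{and}\qquad|F(0,p)|\ge\delta^{1/n}\,|\langle f(0,p),y\rangle|.
\end{equation}
Fix a compact set $K\subset S$ whose complement has area at most $1/n$. For every unit vector $y$, the holomorphic function $\langle f(0,\cdot),y\rangle$ is not identically zero on the connected surface $S$. So $\int_K\log|\langle f(0,\cdot),y\rangle|$ is finite and depends continuously on $y$. By compactness of the unit sphere it is at least $-C_f$.

Using the first bound in \eqref{eq:two bounds} outside of $K$ and the second on $K$, we get
$$
\int_S\log|F(0,\cdot)|\ge\tfrac2n\log\delta-C_f.
$$
This proves (3).
\end{proof}

\subsection{Jensen's formula}
\label{sect:jensen}

The energy density was chosen to be controlled by the Laplacian of a subharmonic function attached to a pair of leaves. This leads to the following bound, in which $\kappa$ is the constant from Lemma \ref{lem:local}.

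\begin{proposition}
\label{prop:energy}
Let $F$, $N$ and $L$ be as in Proposition \ref{prop:zeros}, and let $u=\frac\kappa N\log(|F|^2+\epsilon)$ with $0<\epsilon\le1$. For $T>0$ and $\tau=\tanh(T+2)$,
$$
\int_{\{|z|<\tau\}\times S\times S}e_u\,\log\frac\tau{|z|}\ \le\ C\Big(\frac{T+C_f}{N}+\frac{NL}{n}\Big).
$$
\end{proposition}

\begin{proof}
Let $\psi:\R\to\R$ be the even $C^2$ function with $\psi(0)=0$ and $\psi''(s)=\frac16(1+|s|)^{-4/3}$. Then $|\psi'|\le\frac12$ and $0\le\psi(s)\le|s|/2$. For $p,q\in S$ write $u_p=u(\cdot,p)$ and define a function on $\D$ by
$$
v_{p,q}=u_p+u_q+\psi(u_p-u_q).
$$
With $\psi'$ and $\psi''$ evaluated at $u_p-u_q$, we compute
$$
Z\oZ v_{p,q}=(1+\psi')\,Z\oZ u_p+(1-\psi')\,Z\oZ u_q+\psi''\,|Zu_p-Zu_q|^2\ \ge\ \tfrac16\,e_u(\cdot,p,q).
$$
So Jensen's formula gives
\begin{equation}
\label{eq:jensen}
\frac1{3\pi}\int_{|z|<\tau}e_u(z,p,q)\log\frac\tau{|z|}\ \le\ \frac1{2\pi}\int_0^{2\pi}v_{p,q}(\tau e^{i\theta})\,d\theta-v_{p,q}(0).
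\end{equation}
We integrate this inequality over $S\times S$, which has measure one.

On the circle we use $v_{p,q}\le\frac32(u_p^++u_q^+)$. Since $|F|\le|f|$ and $|f|\ge1$, we have $u^+\le\frac\kappa N\log(2|f|^2)$. Also $1-\tau\ge e^{-2(T+2)}$. By concavity of the logarithm and Proposition \ref{prop:functions}, when $|z|=\tau$ we have
$$
\int_Su^+(z,\cdot)\le\frac\kappa N\Big(\log2+2\log\int_S|f(z,\cdot)|\Big)\le\frac\kappa N\,(8T+C_f).
$$

At the center we use $v_{p,q}\ge u_p+u_q$. By Proposition \ref{prop:zeros},
$$
\int_{S\times S}v_{p,q}(0)\ge\frac{4\kappa}N\int_S\log|F(0,\cdot)|\ge-\frac{8\kappa NL}n-\frac{4\kappa C_f}N.
$$
Inserting these two bounds into \eqref{eq:jensen} completes the proof.
\end{proof}

\subsection{The frequency of large disks}
\label{sect:frequency}

We now compare the lower bound on energy from \S\ref{sect:local} with the upper bound just obtained.

\begin{proof}[Proof of Theorem \ref{thm:main}]
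We may assume $r<1$, since otherwise the frequency is zero. It suffices to bound the limit superior by $C/(r^8n)$ for every positive integer $n\le d(S)$. This is trivial when $n=1$, so let $n\ge2$ and fix $f$ as in Proposition \ref{prop:functions}.

For $T>3$ consider the set
$$
\mathcal Z=\big\{z\in\D:~3\le\operatorname{artanh}|z|\le T\text{ and }\rho(A_zS)>r\big\}.
$$
Let $\{a_i\}$ be a maximal subset of $\mathcal Z$ whose points are at hyperbolic distance at least $2$ from one another. This set is finite. Put $t_i=\operatorname{artanh}|a_i|$ and $L=\sum_i\log(1/|a_i|)$. Observe that $\log(1/|a_i|)=\log\coth t_i$ lies between two constant multiples of $e^{-2t_i}$.

First we bound the frequency in terms of $L$. The map $(t,\theta)\mapsto e^{-2i\theta}\tanh t$ carries $dt\,d\theta/2\pi$ to a measure whose density with respect to hyperbolic area is $1/(\pi\sinh2t)$. The balls of radius $2$ about the points $a_i$ cover $\mathcal Z$, and the $i$-th ball has measure at most $Ce^{-2t_i}$. Therefore
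\begin{equation}
\label{eq:freq}
T\cdot\Freq_T(S,r)\le3+CL.
\end{equation}

Next we bound $L$. Let $j_i$ be the embedding given by Proposition \ref{prop:box} at $a_i$. Fix $N\ge1$ and apply Proposition \ref{prop:zeros} to the points $x_i=j_i(0,0)$. The resulting map $F$ is not identically zero by statement (3) of that proposition. Since $X$ is connected, no $F\circ j_i$ is identically zero. There are only finitely many $i$, so by Lemma \ref{lem:local} we can choose $\epsilon\in(0,1]$ so that $u=\frac\kappa N\log(|F|^2+\epsilon)$ satisfies $E(u\circ j_i)\ge1$ for every $i$.

The balls $m_{a_i}(\Delta)$ are disjoint and lie in $\{|z|<\tau\}$, where $\tau=\tanh(T+2)$. On the $i$-th ball,
$$
\log\frac\tau{|z|}\ge\log\coth(t_i+1)-\log\coth(t_i+2)\ge c\log\frac1{|a_i|}.
$$
So by Proposition \ref{prop:box}, the integral in Proposition \ref{prop:energy} is at least $cr^4L$. We conclude that there is an absolute constant $C_1\ge1$ so that
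\begin{equation}
\label{eq:final}
r^4L\le C_1\Big(\frac{T+C_f}N+\frac{NL}n\Big)\quad\text{for every integer $N\ge1$.}
\end{equation}

If $r^4n<2C_1$, then $2C_1/(r^8n)>1$ and there is nothing to prove. Otherwise take $N=\lfloor r^4n/(2C_1)\rfloor$, which is at least $r^4n/(4C_1)$. The last term of \eqref{eq:final} is then at most half of the left side, and so
$$
L\le\frac{8C_1^2\,(T+C_f)}{r^8n}.
$$
The constant $C_f$ does not depend on $T$. We substitute this bound into \eqref{eq:freq}, divide by $T$, and let $T\to\infty$.
\end{proof}

\subsection{Invariant measures}
\label{sect:measures}

Both of the remaining theorems follow from the next bound.

\begin{proposition}
\label{prop:family}
In every invariant family, for all $r>0$ and $n\ge1$,
$$
\nu\big\{x:~\rho(S_x)>r\text{ and }d(S_x)\ge n\big\}\le\frac C{r^8n}.
$$
\end{proposition}

\begin{proof}
The set $\Xi_n=\{x:d(S_x)\ge n\}$ is invariant under $P$. Each matrix $g_tR_\theta$ can be written as $Rh$, with $R$ a rotation and with $h\in P$ depending continuously on $(t,\theta)$. Then $\rho(g_tR_\theta S_x)=\rho(S_{hx})$. By invariance of $\nu$ and Fubini's theorem, for every $T$ the measure in the statement equals
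$$
\int_{\Xi_n}\Freq_T(S_x,r)\,d\nu(x).
$$
The integrand lies in $[0,1]$, so the result follows from Fatou's lemma and Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measures}]
Letting $n\to\infty$ in Proposition \ref{prop:family} shows that for each $r>0$, the set where $\rho(S_x)>r$ and $d(S_x)=\infty$ has measure zero. Every translation surface has $\rho>0$, so $d(S_x)$ is finite almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
A surface of finite type and genus $g$ has complexity at least $g$. So the first inequality in (1) follows from Proposition \ref{prop:family}. The second follows by integrating $\min\{1,Cr^{-8}/g\}$ over $r>0$.

For (2), let $n=2g+1$ and scale $\bX_n$ to have unit area. This surface has genus $g$. By \cite{V}, its Veech group acts on $\D$ as the $(2,n,\infty)$ triangle group, with a point of order $n$ at the origin. The invariant probability measure projects to normalized hyperbolic area on the quotient, whose total area is bounded independently of $n$.

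In the triangle with angles $\pi/n$, $\pi/2$ and $0$, the distance $\ell$ from the first vertex to the opposite side satisfies $\cosh2\ell=1/\sin(\pi/n)$. Since $n\ge5$ we have $\ell>\frac12$. So a fundamental domain contains a sector of radius $\frac12$ and angle $2\pi/n$ at the origin, and this sector has probability at least $c/g$.

A regular $n$-gon of area $\frac12$ has inradius $(2n\tan\frac\pi n)^{-1/2}>0.37$. For $z$ in the sector we therefore have $\rho(A_z\bX_n)\ge0.37\,e^{-1/2}>\frac15$.
\end{proof}

Since $d(\bX_{2g+1})=3g-2$, the proof of Proposition \ref{prop:family} shows that the dependence on $d(S)$ in Theorem \ref{thm:main} is also optimal.

\subsection{Affine automorphisms}
\label{sect:affine}

The second half of the following proof is the Hopf argument, in the form developed by Babillot \cite{Ba} and Coud\`ene \cite{Co}.

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
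Let $\Gamma$ be a lattice contained in the Veech group. If $S$ had finite area, then after scaling, the assignment $h\Gamma\mapsto hS$ would be an invariant family over $\SL(2,\R)/\Gamma$ with no surface of finite type. This contradicts Theorem \ref{thm:measures}, so the area is infinite.

Let $V$ be the unitary operator $\eta\mapsto\eta\circ\phi$ on $L^2(S)$. Let $\mathcal H_\pm$ be the closed span of all weak limit points of the sequences $V^{\pm n}\eta$ as $n\to+\infty$, where $\eta$ ranges over $L^2(S)$. A function $\eta'$ is orthogonal to $\mathcal H_\pm$ exactly when $V^{\mp n}\eta'\to0$ weakly. This holds exactly when $\langle V^{\mp n}\eta',\eta'\rangle\to0$, and the latter condition does not depend on the sign. So $\mathcal H_+=\mathcal H_-$.

Let $\partial^s$ denote differentiation in the contracting eigendirection of the derivative of $\phi$, and let $\lambda^s$ be the corresponding eigenvalue. If $\eta$ is smooth with compact support, then $\partial^sV^n\eta=(\lambda^s)^nV^n\partial^s\eta$ tends to zero in $L^2$. By density of such $\eta$, every element of $\mathcal H_+$ has zero distributional derivative in the contracting direction. In the same way, every element of $\mathcal H_-$ has zero derivative in the expanding direction.

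So the elements of $\mathcal H_+=\mathcal H_-$ are constant, and they vanish because the area is infinite. Thus $V^{-n}\eta\to0$ weakly for every $\eta\in L^2(S)$. Taking $\eta$ to be the indicator function of $\mathcal A$ and pairing with that of $\mathcal B$ finishes the proof.
\end{proof}

\end{document}
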